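\documentclass[12pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,fullpage}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\def\R{\mathbb{R}}
\def\E{\mathbb{E}}
\def\U{\mathcal{U}_{ad}}
\def\cE{\mathcal{E}}
\def\vf{\varphi}
\def\ve{\varepsilon}
\def\wt{\widetilde}
\DeclareMathOperator{\Ent}{Ent}
\DeclareMathOperator{\Var}{Var}

\begin{document}

\title{Logarithmic Sobolev inequalities for controlled stochastic equations on Hilbert spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the laws that can be reached by adding a bounded adapted control to a stochastic equation with additive noise and one-sided Lipschitz drift. If the uncontrolled laws satisfy a logarithmic Sobolev inequality, then so do the reachable laws. The constant does not depend on the dimension or on any regularity of the control, it stays bounded for large times, and its growth $e^{CK^2}$ in the bound $K$ on the control is optimal. This gives the inequality for the stationary laws of dissipative stochastic partial differential equations perturbed by an arbitrary bounded Borel drift. We also show that, for small step sizes, the invariant measure of the unadjusted Langevin algorithm inherits the inequality from a smooth target, which answers a question of Vempala and Wibisono. The approach is to replace the controlled equation by a bilinear Kolmogorov equation in the $L^p$ spaces of the uncontrolled laws.
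\end{abstract}

\maketitle

\section{Introduction}

The subject of this paper is the law $\mu^u_t$ of the solution to the controlled equation
\begin{equation}\label{sde}
 dX(t)=A(X(t))\,dt+u(t)\,dt+dW(t)
\end{equation}
on a separable Hilbert space $H$. Here $W$ is a cylindrical Wiener process on a filtered probability space, $X(0)$ is $\mathcal F_0$-measurable, and the control belongs to
\[
 \U=\{u:\ u \text{ is $H$-valued and progressively measurable},\ |u(t)|\le K\}.
\]
The filtration may be larger than that of $W$. Thus weak solutions of the closed loop equation, in which $u(t)=b(t,X(t))$ for a Borel map $b$ with $|b|\le K$, are included. One may also read $b$ as a non-conservative force which drives the system out of equilibrium.

For a probability measure $\mu$ on $H$, let $\Lambda(\mu)\in[0,\infty]$ be the best constant in the logarithmic Sobolev inequality
\begin{equation}\label{lsi}
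 \Ent_\mu(f^2)\le 2\Lambda(\mu)\int_H|Df|^2\,d\mu,\qquad f\in C^1_b(H).
\end{equation}
We consider the following perturbation problem.
\begin{enumerate}
\item[$(P)$] \emph{Suppose that the laws of the uncontrolled equation satisfy \eqref{lsi}. Do the controlled laws, and the invariant measures of the closed loop equations, satisfy \eqref{lsi} with a constant that is independent of the dimension and depends on the control only through $K$?}
\end{enumerate}

Two special cases are well known. If $A$ and $b$ are gradients, the invariant measure is explicit, and the answer is given by the theorem of Aida and Shigekawa \cite{AS94}, which complements that of Holley and Stroock \cite{HS87}; see \cite{BP25,FMS24} for refinements by transport maps. If $A=0$ and $u$ is constant in time and independent of $W$, then $\mu^u_1$ is a Gaussian mixture. Even in this case a dimension-free bound was a conjecture \cite{BGMZ18}, until it was proved by Chen, Chewi and Niles-Weed \cite{CCN21}.

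For a general $b$ the invariant measure has no explicit form. Its density is known to exist and to have good integrability and Sobolev regularity \cite{BKS23,S87,W17}, but these properties do not give \eqref{lsi}. The results on \eqref{lsi} that we know all involve derivatives of the perturbation. Da Prato, Debussche and Goldys \cite{DDG02} assume that the full drift is dissipative. The method of Wang \cite{W97} and its later developments \cite{DRW09,HKMR25,RW03} need a one-sided Lipschitz bound on the full drift, as does the Poincar\'e inequality in \cite{M23}. Monmarch\'e and Wang \cite{MW25}, and Monmarch\'e, Ren and Wang \cite{MRW24} in the time dependent case, impose conditions on the divergence of the perturbation. To the best of our knowledge, Problem $(P)$ has remained open, even for $A=0$ and for $A(x)=-x$.

There are two main difficulties. First, for measurable $b$ there is no curvature bound, and the Harnack inequality for the density degenerates with the dimension. Second, although the law of the controlled path has an explicit Girsanov density, one cannot prove \eqref{lsi} on path space and then project. The inequality already fails for the joint law at two times (Proposition \ref{prop-sharp}).

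Our starting point is the idea of Barbu, R\"ockner and Zhang \cite{BRZ20}. In order to construct optimal feedbacks, they replace the stochastic equation by the deterministic Kolmogorov equation, in which the control appears bilinearly. They study this equation in the $L^2$ space of an invariant measure of the \emph{uncontrolled} system, where the energy identity absorbs the control term uniformly over the admissible set. We apply this idea to
\begin{equation}\label{ke}
 \partial_s\vf+\tfrac12\Delta\vf+\langle A,D\vf\rangle+\langle b,D\vf\rangle=0,\qquad \vf_t=f,
\end{equation}
in the $L^p$ spaces of the uncontrolled laws, with an exponent that moves in time as in Gross's theorem \cite{G75}.

More precisely, we obtain two estimates for an event of probability $e^{-R^2}$, neither of which suffices alone. The energy estimate shows that the controlled dynamics smooths out such an event over times $\tau\gtrsim K/R$. A gradient estimate for \eqref{ke} gives a local entropy bound, which loses a factor of order $e^{CKR\tau}$ and is therefore useful for $\tau\lesssim1/R$. The two ranges meet at $\tau\approx(1+K)/R$, at the price of a factor $e^{C(1+K^2)}$. This solves Problem $(P)$ for one-sided Lipschitz $A$.

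Comparison with the uncontrolled dynamics also applies to time discretization. For a target measure $\nu=e^{-V}dx$ on $\R^d$, the unadjusted Langevin algorithm is the Markov chain
\begin{equation}\label{ula}
 Y_{k+1}=Y_k-\tfrac h2DV(Y_k)+\sqrt h\,\xi_k,
\end{equation}
with independent standard Gaussian vectors $\xi_k$. Its invariant measure $\nu_h$ differs from $\nu$. Vempala and Wibisono \cite{VW19} proved exponential convergence to $\nu_h$ in R\'enyi divergence under the assumption $\Lambda(\nu_h)<\infty$. This is known for strongly convex $V$, and they left open the following question.
\begin{enumerate}
\item[$(P')$] \emph{If $DV$ is Lipschitz and $\nu$ satisfies \eqref{lsi}, does $\nu_h$ satisfy \eqref{lsi}?}
\end{enumerate}
Later work bounds the distance to $\nu$ without this assumption \cite{CELSZ22}, or obtains a Poincar\'e inequality for $\nu_h$ at high diffusivity \cite{LMM25}. We answer $(P')$ affirmatively for small $h$, with the constant of $\nu$ up to a universal factor.

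\medskip
{\bf Notation.} The letters $C,c$ denote positive universal constants, which may change from line to line. We write $m(f)=\int f\,dm$ and $\Ent_m(f)=m(f\log f)-m(f)\log m(f)$. For $f\ge0$ we set $\|f\|_{p,m}=m(f^p)^{1/p}$ if $p\ne0$, and $\|f\|_{0,m}=\exp m(\log f)$. This quantity is nondecreasing in $p\in\R$. We use repeatedly that $\Lambda(\cdot)$ is lower semicontinuous under weak convergence, which is clear from \eqref{lsi}.

\section{Formulation of the main results}\label{sec-main}

We begin in finite dimensions. Let $\nu_t$ be the law at time $t$ of the solution to \eqref{sde} with $u\equiv0$ and the same initial law $\nu_0$. Fix $T>0$ and assume the following.
\begin{enumerate}
\item[(H1)] $H=\R^d$, the map $A$ is smooth with bounded derivatives of all positive orders, and for some $\kappa\ge0$,
\[
 \langle A(x)-A(y),x-y\rangle\le\kappa|x-y|^2,\qquad x,y\in H.
\]
\item[(H2)] For some $\Lambda>0$ we have $\Lambda(\nu_t)\le\Lambda$ for all $t\in[0,T]$.
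\end{enumerate}

\begin{remark}\label{rem-be}
The smoothness in $(H1)$ enters no constant. Hypothesis $(H2)$ holds if $\nu_0$ is invariant and satisfies \eqref{lsi}. It also holds if $\nu_0$ is a Dirac mass: by the local Bakry--\'Emery inequality \cite[Section 5.5]{BGL14}, in that case $\Lambda(\nu_t)\le\int_0^te^{2\kappa r}dr$, and this remains true for negative $\kappa$.
\end{remark}

\begin{theorem}\label{thm-main}
(Reachable laws) Assume $(H1)$ and $(H2)$, and let $\chi=\max\{1,\kappa\Lambda,\Lambda/T\}$. Then for every $u\in\U$,
\begin{equation}\label{main}
 \Lambda(\mu_T^u)\le\Lambda\exp\big(C\chi^3(1+K^2\Lambda)\big).
\end{equation}
\end{theorem}

\begin{theorem}\label{thm-inv}
(Invariant measures) Assume $(H1)$, and suppose that the uncontrolled equation has an invariant probability measure $\nu$ with $\Lambda(\nu)\le\Lambda$. Let $b:\R^d\to\R^d$ be Borel with $|b|\le K$. Then the closed loop equation has a unique invariant probability measure $\mu^b$, and $\Lambda(\mu^b)$ obeys the bound \eqref{main} with $\chi=\max\{1,\kappa\Lambda\}$.
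\end{theorem}

In infinite dimensions we treat singular dissipative equations of the type studied in \cite{DR02}.
\begin{enumerate}
\item[(H3)] $A=\wt A+F$, where $\wt Ae_k=-\lambda_ke_k$ for an orthonormal basis $\{e_k\}$ of $H$ and $\lambda_k\ge\omega>0$, and where $F:D(F)\subseteq H\to H$ is the minimal section of an m-dissipative, possibly multivalued, operator.
\end{enumerate}
Under $(H3)$, a solution is a progressively measurable $H$-valued process $X$ with the following properties. Almost surely, $X(s)\in D(F)$ for a.e.\ $s$, the function $|X|+|F(X)|$ is locally integrable in time, and \eqref{sde} holds when tested against each $e_k$.

\begin{theorem}\label{thm-hilbert}
(Equations on Hilbert spaces) Assume $(H3)$ and let $u\in\U$. If $X$ is a solution with deterministic initial value, then for every $t>0$,
\begin{equation}\label{hilbert}
 \Lambda(\mu^u_t)\le\omega^{-1}\exp\big(C(1+K^2/\omega)\big).
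\end{equation}
For an arbitrary initial value, the same bound holds for every weak limit point of $\mu_t^u$ as $t\to\infty$. In particular, it holds for the one-time law of every stationary solution of a closed loop equation with bounded Borel feedback.
\end{theorem}

Our last result concerns Problem $(P')$.

\begin{theorem}\label{thm-ula}
(Langevin algorithm) Let $\nu=e^{-V}dx$ be a probability measure on $\R^d$ such that $DV$ is $L$-Lipschitz and $\Lambda(\nu)\le\Lambda$. Set
\[
 \chi=\max\{1,L\Lambda\},\qquad h_0=\frac{c\,\Lambda}{\chi^4\log(e\chi)}.
\]
If $0<h\le h_0$, then the chain \eqref{ula} has a unique invariant probability measure $\nu_h$, and $\Lambda(\nu_h)<\infty$. If $h\le h_0/d$, then $\Lambda(\nu_h)\le C\Lambda$.
\end{theorem}

\begin{remark}
The dependence on $K$ in \eqref{main} is optimal up to the value of $C$, by Proposition \ref{prop-sharp}. We do not claim that the powers of $\chi$, or the step size in Theorem \ref{thm-ula}, are optimal. The analogue of $(P')$ for the Poincar\'e inequality is not treated here.
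\end{remark}

Section \ref{sec-ke} contains the analysis of the Kolmogorov equation and proves \eqref{main} for smooth feedbacks. In Section \ref{sec-sde} we return to the stochastic equation and deduce Theorems \ref{thm-main}, \ref{thm-inv} and \ref{thm-hilbert}. Section \ref{sec-appl} gives applications, among them the proof of Theorem \ref{thm-ula}.

\section{Estimates for controlled Kolmogorov equations}\label{sec-ke}

In this section $(H1)$ and $(H2)$ are in force. Replacing $X(t)$ by $\Lambda^{-1/2}X(\Lambda t)$ changes $(\Lambda,\kappa,K,T)$ into $(1,\kappa\Lambda,K\sqrt\Lambda,T/\Lambda)$. So we assume $\Lambda=1$ and put
\[
 \theta=1/\chi=\min\{1,1/\kappa,T\}.
\]

Fix $b\in C_b^\infty([0,T]\times\R^d;\R^d)$ with $|b|\le K$. Let $P_t$ be the uncontrolled semigroup, let $P^b_{s,t}$ be the transition operators of the closed loop equation, and let $\mu_t=\nu_0P^b_{0,t}$. For $s<t$ the transition probabilities are equivalent to Lebesgue measure. For $f\in C_b^\infty$, the function $\vf_s=P^b_{s,t}f$ is a classical solution to \eqref{ke}, with bounded spatial derivatives of all orders.

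\subsection{Energy and gradient estimates}

The first lemma is an $L^p$ version of the energy estimate in \cite{BRZ20}. For $K=0$ it reduces to hypercontractivity \cite{G75} and reverse hypercontractivity \cite{MOS13}.

\begin{lemma}\label{lem-energy}
Let $0\le s\le t\le T$, let $f\ge0$ be bounded and Borel, and let $p>0$. Set $p_*=1+(p-1)e^{(t-s)/2}$. Then
\begin{align}
 \|P^b_{s,t}f\|_{p_*,\nu_s}&\le e^{2K^2/(p-1)}\|f\|_{p,\nu_t}&&\text{if }p>1,\label{hyp}\\
 \|P^b_{s,t}f\|_{p_*,\nu_s}&\ge e^{-2K^2/(1-p)}\|f\|_{p,\nu_t}&&\text{if }p<1.\label{rev}
\end{align}
For $p<1$ we also have, pointwise,
\begin{equation}\label{point}
 P^b_{s,t}f\ge e^{-K^2(t-s)/(2(1-p))}(P_{t-s}f^p)^{1/p}.
\end{equation}
\end{lemma}

\begin{proof}
By approximation we may assume that $f\in C_b^\infty$ and $\inf f>0$. Let $\vf_r=P^b_{r,t}f$. For a smooth function $p(r)$ put
\[
 n(r)=\log\|\vf_r\|_{p(r),\nu_r},\qquad
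 \sigma_r=\frac{\vf_r^{p(r)}\nu_r}{\nu_r(\vf_r^{p(r)})},\qquad
 J(r)=\sigma_r(|D\log\vf_r|^2).
\]
Along the uncontrolled process, \eqref{ke} gives $d\vf=-\langle b,D\vf\rangle dr+\langle D\vf,dW\rangle$. Hence, by It\^o's formula, wherever $p(r)\neq0$,
\begin{equation}\label{ndot}
 n'=p'\,\frac{\Ent_{\nu_r}(\vf^p)}{p^2\nu_r(\vf^p)}+\frac{p-1}2J-\sigma_r(\langle b,D\log\vf\rangle).
\end{equation}
By $(H2)$ the factor multiplying $p'$ lies in $[0,J/2]$. The last term is at most $K\sqrt J$ in absolute value.

Take $p(r)=1+(p-1)e^{(t-r)/2}$, so that $p'(r)=-(p(r)-1)/2$. This function vanishes at most once, and $n$ is continuous there. If $p>1$, then
\[
 n'\ge\frac{p(r)-1}4J-K\sqrt J\ge-\frac{K^2}{p(r)-1}.
\]
If $p<1$, we get in the same way $n'\le K^2/(1-p(r))$. Since $\int_s^t|p(r)-1|^{-1}dr\le2/|p-1|$, we obtain \eqref{hyp} and \eqref{rev}.

For \eqref{point}, start the uncontrolled process from a point at time $s$ and keep $p$ constant. Then \eqref{ndot} gives $n'\le K^2/(2(1-p))$, without using $(H2)$.
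\end{proof}

Since $\mu_t(f)=\|P^b_{0,t}f\|_{1,\nu_0}$, the choice $s=0$ yields
\begin{equation}\label{compare}
 e^{-2K^2/\delta}\|f\|_{1-\delta,\nu_t}\le\mu_t(f)\le e^{2K^2/\delta}\|f\|_{1+\delta,\nu_t},\qquad 0<\delta\le1.
\end{equation}

In the next lemma, the dependence of the constant on $q-1$ is essential.

\begin{lemma}\label{lem-grad}
Let $\tau=t-s\in(0,\theta]$, $q\in(1,2]$ and $f\in C_b^\infty$. Then
\[
 |DP^b_{s,t}f|\le Ce^{CK^2\tau/(q-1)}\big(P^b_{s,t}|Df|^q\big)^{1/q}.
\]
\end{lemma}

\begin{proof}
Put $p=\sqrt q$, so that $p-1\ge(q-1)/3$. By $(H1)$, the derivative $J_r$ of the uncontrolled flow has operator norm at most $e^{\kappa r}\le e$ for $r\le\theta$. Hence $|DP_rg|\le eP_r|Dg|$. We also use the Bismut--Elworthy--Li formula \cite{EL94},
\[
 \langle DP_rg,v\rangle=\frac1r\,\E\Big[g(X(r))\int_0^r\langle J_\sigma v,dW(\sigma)\rangle\Big].
\]
For $|v|=1$ the stochastic integral has quadratic variation at most $e^2r$, so its $L^{p/(p-1)}$ norm is at most $C\sqrt{r/(p-1)}$. Thus
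\begin{equation}\label{bel}
 |DP_rg|\le\frac{C_0}{\sqrt{(p-1)r}}\,(P_r|g|^p)^{1/p},\qquad 0<r\le\theta,
\end{equation}
with a universal constant $C_0$.

Let $\psi_r=P^b_{t-r,t}f$. Duhamel's formula for \eqref{ke} reads
\[
 \psi_r=P_rf+\int_0^rP_\sigma\langle b(t-r+\sigma,\cdot),D\psi_{r-\sigma}\rangle\,d\sigma .
\]
For $\eta>0$ put $w_r=(P_r(|Df|+\eta)^p)^{1/p}$, so that $(P_\sigma w_{r-\sigma}^p)^{1/p}=w_r$. Set $a=C_0K/\sqrt{p-1}$, $\lambda=4\pi a^2$, and
\[
 G=\sup_{r\le\tau,\ x\in\R^d}e^{-\lambda r}\frac{|D\psi_r(x)|}{w_r(x)}<\infty.
\]
By \eqref{bel},
\[
 |D\psi_r|\le e\,w_r+aG\,w_r\int_0^r\sigma^{-1/2}e^{\lambda(r-\sigma)}d\sigma\le\Big(e+\frac G2\Big)e^{\lambda r}w_r .
\]
Therefore $G\le2e$. Letting $\eta\to0$ gives $|DP^b_{s,t}f|\le2e^{1+\lambda\tau}(P_\tau|Df|^p)^{1/p}$. It remains to apply \eqref{point} to the function $|Df|^q$ with the exponent $1/p$.
\end{proof}

\begin{lemma}\label{lem-local}
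Let $\tau=t-s\in(0,\theta]$, let $m=P^b_{s,t}(x,\cdot)$, and let $f:\R^d\to[0,1]$ be Lipschitz. Then
\begin{equation}\label{local1}
 m(f=0)\,m(f=1)\le Ce^{CK^2}m(|Df|^2).
\end{equation}
If $\ell\ge4$ and $m(f^2)\le e^{-\ell}$, then for every $\ve\in(0,1/2]$,
\begin{equation}\label{local2}
 m(f=1)\le C\,\frac\tau\ell\,\exp\Big(\frac{CK^2\tau}\ve+2\ve\ell\Big)\,m(|Df|^2).
\end{equation}
\end{lemma}

\begin{proof}
Put $g=f^2+e^{-\ell}$, and assume first that $f\in C_b^\infty$. By It\^o's formula,
\[
 \Var_m(f)=\int_s^tP^b_{s,r}|DP^b_{r,t}f|^2(x)\,dr,\qquad
 \Ent_m(g)=\frac12\int_s^tP^b_{s,r}\Big(\frac{|DP^b_{r,t}g|^2}{P^b_{r,t}g}\Big)(x)\,dr .
\]
Lemma \ref{lem-grad} with $q=2$ gives $\Var_m(f)\le Ce^{CK^2}m(|Df|^2)$.

Next take $q=1+\ve$ and write $P=P^b_{r,t}$. By H\"older's inequality, and since $f^{2q/(2-q)}\le g$ and $Pg\ge e^{-\ell}$,
\[
 \frac{(P|Dg|^q)^{2/q}}{Pg}\le4P|Df|^2\,(Pg)^{(2-q)/q-1}\le4e^{2\ve\ell}P|Df|^2 .
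\]
Together with Lemma \ref{lem-grad}, this gives
\[
 \Ent_m(g)\le C\tau\exp\big(CK^2\tau/\ve+2\ve\ell\big)\,m(|Df|^2).
\]
Both bounds extend to Lipschitz $f$ by mollification, because $m$ has a density.

Now \eqref{local1} follows from $\Var_m(f)\ge m(f=0)m(f=1)$. For \eqref{local2}, note that $\bar g=m(g)\le2e^{-\ell}$ and that $\Ent_m(g)$ is the integral of the nonnegative function $g\log(g/\bar g)-g+\bar g$. On $\{f=1\}$ this function is at least $\ell-\log2-1\ge\ell/2$.
\end{proof}

\subsection{The inequality for smooth feedbacks}

To use \eqref{local2}, we need to know that a rare event at time $T$ is still unlikely a short time earlier, from all but very few states.

\begin{lemma}\label{lem-back}
Let $R\ge R_0:=100(1+K)/\theta$, and put
\[
 \tau=100(1+K)/R,\qquad \ell=(1+K)R.
\]
If $0\le g\le1$ and $\mu_T(g)\le e^{-R^2}$, then the set $B=\{P^b_{T-\tau,T}\,g>e^{-\ell}\}$ satisfies $\mu_{T-\tau}(B)\le e^{-R^2-R}$.
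\end{lemma}

\begin{proof}
Note that $\tau\le\theta\le1$, and let $\delta=\tau/20$. By the first inequality in \eqref{compare},
\[
 \nu_T(g)\le\nu_T(g^{1-\delta})\le\exp\big(2K^2/\delta-(1-\delta)R^2\big).
\]
Apply \eqref{hyp} on $[T-\tau,T]$ with $p=2$, for which $p_*\ge2+\tau/2$. Markov's inequality with the exponent $2+\tau/2\le3$, together with $g^2\le g$, gives
\[
 \nu_{T-\tau}(B)\le e^{3\ell+6K^2}\nu_T(g)^{1+\tau/4}.
\]
By the second inequality in \eqref{compare}, $\mu_{T-\tau}(B)\le e^{2K^2/\delta}\nu_{T-\tau}(B)^{1-\delta}$. Since $(1-\delta)^2(1+\tau/4)\ge1+\tau/8$, these three bounds combine to
\[
 \log\mu_{T-\tau}(B)\le3\ell+\frac{96K^2}\tau-\Big(1+\frac\tau8\Big)R^2 .
\]
Finally, $96K^2/\tau\le\ell$, $\tau R^2/8\ge12\ell$ and $\ell\ge R$.
\end{proof}

The passage from a defective inequality to \eqref{lsi} is classical; see \cite[Section 5.1]{BGL14} and \cite{RW01}. We record the quantitative form that we need.

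\begin{lemma}\label{lem-tight}
Let $\mu$ be an absolutely continuous probability measure on $\R^d$, and write $\cE(g)=\mu(|Dg|^2)$. Suppose that
\[
 \Ent_\mu(g^2)\le a\,\cE(g)+\beta\mu(g^2)
\]
for all bounded Lipschitz $g$. Let $\gamma$ be the infimum of $\cE(f)$ over all Lipschitz $f:\R^d\to[0,1]$ with $\mu(f=0)\ge\frac12$ and $\mu(f=1)\ge\frac12e^{-4(\beta+2)}$. Then
\[
 \Lambda(\mu)\le C(1+\beta)\max\{a,1/\gamma\}.
\]
If $\beta\le1/2$, then $\Lambda(\mu)\le Ca$.
\end{lemma}

\begin{proof}
Let $g\ge0$ satisfy $\mu(g=0)\ge1/2$ and $\mu(g^2)=1$. If $\cE(g)<1/a$, then $\mu(g^2\log_+g^2)\le\beta+2$. In that case each of the sets $\{g^2>e^{4(\beta+2)}\}$ and $\{g<1/2\}$ contributes at most $1/4$ to $\mu(g^2)$, so $\mu(g\ge1/2)\ge\frac12e^{-4(\beta+2)}$. The choice $f=\min\{2g,1\}$ then gives $4\cE(g)\ge\gamma$. Hence $\mu(g^2)\le C_P\cE(g)$ with $C_P=\max\{a,4/\gamma\}$. If $\beta\le1/2$, we may instead take $C_P=a/(\log2-1/2)$, because $\Ent_\mu(g^2)\ge\log2$ by Jensen's inequality.

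Applying this to the positive and negative parts of a function minus its median, we get $\Var_\mu\le C_P\cE$. We conclude by Rothaus's lemma \cite[Lemma 5.1.4]{BGL14}, which states that $\Ent_\mu(g^2)\le\Ent_\mu((g-\mu(g))^2)+2\Var_\mu(g)$.
\end{proof}

\begin{proposition}\label{prop-smooth}
We have $\Lambda(\mu_T)\le\exp(C(1+K^2)/\theta^3)$.
\end{proposition}

\begin{proof}
Write $\mu=\mu_T$ and $\cE(g)=\mu(|Dg|^2)$.

\emph{Step 1: rare events.} Let $f:\R^d\to[0,1]$ be Lipschitz with $\mu(f^2)\le e^{-R^2}$, where $R\ge R_0$. Take $\tau$, $\ell$ and $B$ from Lemma \ref{lem-back} with $g=f^2$. For $x\notin B$ we apply \eqref{local2} to $P^b_{T-\tau,T}(x,\cdot)$ with $\ve=(1+K)/R\le1/100$. With these choices,
\[
 K^2\tau/\ve=100K^2,\qquad \ve\ell=(1+K)^2,\qquad \tau/\ell=100/R^2 .
\]
Integrating against $\mu_{T-\tau}$, we find
\begin{equation}\label{weak}
 R^2\mu(f=1)\le e^{C(1+K^2)}\cE(f)+R^2e^{-R^2-R}.
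\end{equation}

\emph{Step 2: a defective inequality.} We use the truncation method of \cite{BCLS95}. Let $g$ be bounded and Lipschitz with $\mu(g^2)=1$. For $k\ge1$ put
\[
 f_k=\min\{(2^{-k}|g|-1)_+,1\},\qquad R_k^2=k\log4 .
\]
Then $\mu(f_k^2)\le4^{-k}=e^{-R_k^2}$. Let $k_0$ be the least $k$ with $R_k\ge R_0$. For $k\ge k_0$, \eqref{weak} gives
\[
 4^kR_k^2\,\mu(|g|\ge2^{k+1})\le e^{C(1+K^2)}\int_{\{2^k<|g|<2^{k+1}\}}|Dg|^2d\mu+R_k^2e^{-R_k}.
\]
On $\{2^{k+1}\le|g|<2^{k+2}\}$ we have $g^2\log g^2\le48\cdot4^kR_k^2$. On $\{|g|<2^{k_0+1}\}$ we have $\log g^2\le R_0^2+2\log4$. Since $\sum_kR_k^2e^{-R_k}<\infty$, summation shows that the hypothesis of Lemma \ref{lem-tight} holds with
\[
 a=e^{C(1+K^2)},\qquad\beta=C(1+K^2)/\theta^2 .
\]

\emph{Step 3: a lower bound on $\gamma$.} Let $f:\R^d\to[0,1]$ be Lipschitz. For $i=0,1$ set $E_i=\{f=i\}$ and $\vf_i=P^b_{T-\theta,T}1_{E_i}$. Apply \eqref{rev} with $p=1-e^{-\theta/2}\ge\theta/3$, for which $p_*=0$. Then apply the second inequality in \eqref{compare} with $\delta=1$. This gives
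\[
 \|\vf_i\|_{0,\nu_{T-\theta}}\ge e^{-4K^2}\nu_T(E_i)^{3/\theta}\ge e^{-16K^2/\theta}\mu(E_i)^{6/\theta}.
\]
By \eqref{local1} and the first inequality in \eqref{compare} with $\delta=1/2$,
\[
 Ce^{CK^2}\cE(f)\ge\mu_{T-\theta}(\vf_0\vf_1)\ge e^{-4K^2}\|\vf_0\vf_1\|_{0,\nu_{T-\theta}}
 \ge e^{-36K^2/\theta}\big(\mu(E_0)\mu(E_1)\big)^{6/\theta},
\]
because $\|\cdot\|_0$ is multiplicative. Hence $1/\gamma\le\exp(C(1+K^2)/\theta^3)$, and Lemma \ref{lem-tight} finishes the proof.
\end{proof}

\section{Logarithmic Sobolev inequalities for stochastic equations}\label{sec-sde}

\subsection{Finite dimensional case}

We now show that smooth feedbacks reach a dense set of laws. The feedback used below is Gy\"ongy's Markovian projection \cite{G86}. Lemma \ref{lem-grad} allows a short direct argument.

\begin{lemma}\label{lem-proj}
Assume $(H1)$ and let $u\in\U$. There are feedbacks $b_n\in C_b^\infty$ with $|b_n|\le K$ such that $\nu_0P^{b_n}_{0,T}\to\mu_T^u$ weakly.
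\end{lemma}

\begin{proof}
Let $M(dt,dx)=\mu^u_t(dx)dt$. Let $b(t,X(t))$ be the conditional expectation of $u(t)$ given $(t,X(t))$, taken on $[0,T]\times\Omega$. Then $|b|\le K$. Choose $b_n\in C_b^\infty$ with $|b_n|\le K$ and $b_n\to b$ in $L^1(M)$.

For $f\in C_b^\infty$ let $\vf^n_t=P^{b_n}_{t,T}f$. By It\^o's formula and \eqref{ke},
\[
 \mu_T^u(f)-\nu_0(\vf_0^n)=\E\int_0^T\langle u(t)-b_n(t,X(t)),D\vf^n_t(X(t))\rangle\,dt
 =\int\langle b-b_n,D\vf^n\rangle\,dM .
\]
Lemma \ref{lem-grad}, whose proof does not use $(H2)$, applied on finitely many consecutive intervals shows that $\sup_n\|D\vf^n\|_\infty<\infty$. So the right-hand side tends to zero.
\end{proof}

\begin{proof}[\bf Proof of Theorem \ref{thm-main}]
Combine Proposition \ref{prop-smooth}, Lemma \ref{lem-proj} and the lower semicontinuity of $\Lambda(\cdot)$, and undo the scaling.
\end{proof}

\begin{proof}[\bf Proof of Theorem \ref{thm-inv}]
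By Girsanov's theorem, the closed loop equation defines a Markov process whose transition probabilities are equivalent to Lebesgue measure. Start it from $\nu$, and call its laws $\mu_t$. By \eqref{compare} with $\delta=1$ and Lemma \ref{lem-proj}, the densities $d\mu_t/d\nu$ are bounded in $L^2(\nu)$. A weak limit point of their time averages is an invariant probability density.

By Doob's theorem, the invariant probability measure $\mu^b$ is unique and $\mu_t\to\mu^b$. Apply Theorem \ref{thm-main} with $T\ge\Lambda$ and let $T\to\infty$.
\end{proof}

\subsection{Infinite dimensional case}

Here it is useful that Theorem \ref{thm-main} covers all adapted controls. We can keep the process $u$ fixed while approximating the equation, so no continuity of a feedback is needed.

\begin{proof}[\bf Proof of Theorem \ref{thm-hilbert}]
Let $F_n$ be the Yosida approximations of $F$. They are Lipschitz and dissipative, and on $D(F)$ they satisfy $|F_n|\le|F|$ and $F_n\to F$. Let $\pi_m$ be the projection onto $H_m=\operatorname{span}\{e_1,\dots,e_m\}$. By mollifying $\pi_mF_n$ on $H_m$, we obtain a smooth dissipative map $G_{n,m}$, with bounded derivatives of all positive orders, which is uniformly within $1/m$ of $\pi_mF_n$.

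For a deterministic $y\in H$, let $Y=Y^{n,m}$ solve
\[
 dY=(\wt AY+G_{n,m}(Y)+\pi_mu)\,dt+\pi_mdW,\qquad Y(0)=\pi_my,
\]
in $H_m$. Fix $t>0$. By Remark \ref{rem-be}, Theorem \ref{thm-main} applies with $T=t$, $\kappa=0$ and $\Lambda=\min\{t,1/\omega\}$, so that $\chi=1$. Hence the law of $Y(t)$, as a measure on $H$, obeys \eqref{hilbert}.

The difference $Y-\pi_mX$ is absolutely continuous in time, and by dissipativity
\[
 \frac d{ds}|Y-\pi_mX|\le-\omega|Y-\pi_mX|+|F_n(\pi_mX)-F(X)|+\frac1m\qquad\text{a.e.}
\]
Dominated convergence, first in $m$ and then in $n$, gives
\[
 \limsup_{n\to\infty}\limsup_{m\to\infty}\E\big[1\wedge|Y^{n,m}(t)-X(t)|\big]\le\E\big[1\wedge e^{-\omega t}|y-X(0)|\big].
\]
If $X(0)=y$, the right-hand side vanishes. In general it tends to zero as $t\to\infty$. In both cases the measure in question is a weak limit of measures that obey \eqref{hilbert}.
\end{proof}

\section{Applications}\label{sec-appl}

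\subsection{It\^o processes with bounded drift}

Taking $A=0$ and $\Lambda=T$ in Theorem \ref{thm-main}, we obtain the following.

\begin{corollary}\label{cor-ito}
Let $W$ be a Brownian motion in $\R^d$, and let $u$ be progressively measurable with $|u|\le K$. Then the law of $W(T)+\int_0^Tu(t)\,dt$ satisfies \eqref{lsi} with constant at most $Te^{C(1+K^2T)}$.
\end{corollary}

For $T=1$ this contains, up to the value of $C$, both special cases mentioned in the Introduction. If $u$ is constant in time and independent of $W$, it is the bound for Gaussian mixtures in \cite{CCN21}. If $\psi$ is $K$-Lipschitz, then F\"ollmer's feedback $D\log P_{1-t}e^\psi$ is bounded by $K$ and leads to the measure proportional to $e^{\psi(x)-|x|^2/2}dx$. This is the Gaussian, Lipschitz case of \cite{AS94}.

\begin{proposition}\label{prop-sharp}
Let $d=1$, $A=0$ and $X(0)=0$.
\begin{enumerate}
\item[(i)] For each $K\ge1$ there is $u\in\U$ with $\Lambda(\mu_1^u)\ge\frac12e^{(K-1)^2/2}$.
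\item[(ii)] There is a control with $|u|\le1$ for which the joint law of $(X(1),X(2))$ satisfies \eqref{lsi} with no finite constant.
\end{enumerate}
\end{proposition}

\begin{proof}
(i) Let $u=\pm K$ with an independent symmetric sign, and let $f(x)=\max\{-1,\min\{x,1\}\}$. Then $\Var f\ge1/2$ and $\mu_1^u(|f'|^2)\le e^{-(K-1)^2/2}$. It remains to recall that \eqref{lsi} implies the Poincar\'e inequality with constant $\Lambda(\mu)$.

(ii) Let $S$ be the union of the intervals $I_R=[R,R+1/R]$ for $R=4,8,16,\dots$. Take $u(t)=0$ for $t\le1$, and $u(t)=1_S(W(1))$ for $t>1$. It suffices to consider the linear image $(\xi,\zeta)=(X(1),X(2)-X(1))$. Here $\xi$ is standard Gaussian and, given $\xi$, the variable $\zeta$ has law $N(1_S(\xi),1)$.

Let $a_R$ be an $R$-Lipschitz function with values in $[0,1]$ that equals $1$ on $I_R$ and vanishes outside $[R-1/R,R+2/R]$. Put $w=\mathbb P(\xi\in I_R)\le e^{-R^2/2}$, so that $\mathbb P(a_R(\xi)\neq0)\le Cw$. With $r=2\log R$ and $f=a_R(\xi)e^{r\zeta/2}$ we have
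\[
 \E f^2\ge we^{r+r^2/2},\qquad
 \E|\partial_\xi f|^2\le CR^2we^{r^2/2}\le C\,\E f^2,\qquad
 \E|\partial_\zeta f|^2=(\log R)^2\,\E f^2 .
\]
On the other hand, Jensen's inequality gives $\Ent(f^2)\ge(R^2/2-C)\E f^2$. Since \eqref{lsi} would extend to $f$ by truncation and mollification, letting $R\to\infty$ proves the claim.
\end{proof}

\subsection{Stochastic reaction-diffusion systems}

Let $H=L^2((0,1);\R^n)$, and consider the system
\begin{equation}\label{rd}
 dX=\big(\partial_\xi^2X+p(X)+q(\xi,X)\big)dt+dW
\end{equation}
with Dirichlet boundary conditions. We assume that $p:\R^n\to\R^n$ is continuous and dissipative, and that $q$ is bounded and Borel. Neither map has to be a gradient.

The Nemytskii operator of $p$ is m-dissipative, so $(H3)$ holds with $\omega=\pi^2$. The process $u(t)=q(\cdot,X(t,\cdot))$ is admissible with $K=\sup|q|$. A weak solution that is jointly continuous in $(t,\xi)$ is a solution in the sense of Section \ref{sec-main}. Theorem \ref{thm-hilbert} therefore gives the following.

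\begin{corollary}
Let $X$ be a jointly continuous weak solution to \eqref{rd} which is either stationary or has a deterministic initial value. Then for every $t$, the law of $X(t)$ satisfies \eqref{lsi} with constant at most $\exp(C(1+\sup|q|^2))$.
\end{corollary}

\subsection{The unadjusted Langevin algorithm}

The chain \eqref{ula} is obtained by sampling \eqref{sde} with $A=-\frac12DV$ and a control that freezes the drift during each step. This control is unbounded, but it is small in an exponential sense. We therefore prove the analogue of \eqref{compare} through Girsanov's formula, which is a standard tool for this algorithm; see \cite{CELSZ22} and the references therein. The analogue of Lemma \ref{lem-local} is elementary here.

\begin{proof}[\bf Proof of Theorem \ref{thm-ula}]
By scaling, and by increasing $L$ if necessary, we assume $\Lambda=1$ and $L=\chi\ge1$. Let $Q$ be the kernel of \eqref{ula}, and let $X$ be the stationary solution to $dX=-\frac12DV(X)dt+dW$. Norms of functions on $\R^d$ refer to $\nu$ unless another measure is indicated. Put
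\[
 \ve=\frac1{200L},\qquad t_0=7\log(eL),\qquad\delta=\frac2\ve\,t_0L^2hd .
\]
We use hypercontractivity and its reverse \cite{BGL14,G75,MOS13} in the following form. For $f,g\ge0$ and exponents with $(a-1)(a'-1)\ge e^{-t}$,
\begin{equation}\label{two}
 \E[g(X(0))f(X(t))]\le\|g\|_a\|f\|_{a'}\quad\text{if }a,a'>1,
\end{equation}
and the opposite inequality holds if $a,a'\in(0,1)$.

\emph{Step 1: the Girsanov density.} Let $u(s)=\frac12\big(DV(X(s))-DV(X(h\lfloor s/h\rfloor))\big)$, and let $Z_t$ be the stochastic exponential of $\int_0^t\langle u,dW\rangle$.

Since $X$ is reversible, subtracting its forward and backward equations shows that $X(s)-X(r)$ is half the difference of two vectors with law $N(0,(s-r)I)$. By convexity,
\[
 \E e^{\lambda|X(s)-X(r)|^2}\le(1-2\lambda h)^{-d/2}\le e^{2\lambda hd}\qquad\text{if }0\le s-r\le h,\quad 0\le\lambda h\le\tfrac14 .
\]
Jensen's inequality in time then gives
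\[
 \E\exp\Big(\lambda\int_0^t|u|^2ds\Big)\le\exp(\lambda tL^2hd/2)\qquad\text{if }0\le\lambda tL^2h\le1 .
\]
For $|r|\ge1$, the Cauchy--Schwarz inequality yields $\E Z_t^r\le(\E\exp(3r^2\int_0^t|u|^2ds))^{1/2}$. If $h\le h_0$ and $c$ is small enough, then $3(2/\ve)^2t_0L^2h\le1$. So $Z$ is a martingale on $[0,t_0]$ by Novikov's criterion, and
\begin{equation}\label{Z}
 \|Z_t\|_{2/\ve}\le e^\delta,\qquad\|Z_t^{-1}\|_{2/\ve}\le e^\delta,\qquad t\le t_0 .
\end{equation}
By Girsanov's theorem, for $t=nh\le t_0$,
\begin{equation}\label{gir}
 \nu(g\,Q^nf)=\E[Z_t\,g(X(0))f(X(t))].
\end{equation}

\emph{Step 2: comparison of $\nu_h$ with $\nu$.} Choose $t=nh\in[\log(2/\ve),t_0]$. Let $\rho\in L^2(\nu)$ be a probability density, and let $\rho'$ be the density of $(\rho\nu)Q^n$. We use \eqref{gir}, H\"older's inequality, \eqref{Z}, and \eqref{two} with $(a,a')=(3/2,1+\ve)$. For $f\ge0$ this gives
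\[
 \nu(\rho'f)\le e^\delta\|\rho(X(0))f(X(t))\|_{1+\ve}\le e^\delta\|\rho\|_2\|f\|_{1+3\ve}.
\]
Thus $\|\rho'\|_r\le e^\delta\|\rho\|_2$ with $r=1+1/(3\ve)\ge4$. By interpolation, $\|\rho'\|_2\le\|\rho'\|_4^{2/3}$, so the bound $\|\rho\|_2\le e^{2\delta}$ is preserved by $Q^n$.

Starting from $\rho=1$ and averaging the iterates, we obtain a $Q^n$-invariant measure $\mu=\rho\nu$ with
\begin{equation}\label{up}
 \|\rho\|_2\le e^{2\delta},\qquad\|\rho\|_r\le e^{3\delta}.
\end{equation}
Since $Q^n$ has a positive density, it has no other invariant probability measure. Hence $\mu$ is the unique invariant probability measure $\nu_h$ of $Q$.

Interpolation also gives $\|\rho\|_{2/5}\ge\|\rho\|_2^{-3}\ge e^{-6\delta}$. By the reverse H\"older inequality and the reverse form of \eqref{two} with $(a,a')=(1/2,1-\ve)$,
\begin{equation}\label{low}
 \mu(f)\ge e^{-\delta}\|\rho(X(0))f(X(t))\|_{1-\ve}\ge e^{-\delta}\|\rho\|_{2/5}\|f\|_{1-2\ve}\ge e^{-7\delta}\|f\|_{1-2\ve}.
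\end{equation}

\emph{Step 3: contraction of entropy.} Now choose $s=kh\in[1/L,2/L]$, and set
\[
 a=1+e^{-s/2}\le2-\frac1{3L},\qquad p=2-\frac1{5L}.
\]
Then $r/(r-2)\le1+7\ve$ and $a(1+7\ve)\le p(1-2\ve)$. We apply \eqref{gir}, then H\"older's inequality with \eqref{Z} and \eqref{up}, then \eqref{two} with $a'=a$, and finally \eqref{low} to $f^p$ and $g^p$. For $f,g\ge0$ we get
\[
 \mu(g\,Q^kf)\le e^{4\delta}\|g(X(0))f(X(s))\|_{1+7\ve}
 \le e^{4\delta}\|g\|_{p(1-2\ve)}\|f\|_{p(1-2\ve)}
 \le e^{18\delta}\|g\|_{p,\mu}\|f\|_{p,\mu}.
\]
Let $w$ be bounded and bounded away from zero, with $\mu(w)=1$. Take $f=w^{1/p}$ and $g=(Q^kw)^{1/p}$. Jensen's inequality for the probability measure $w(y)Q^k(x,dy)\mu(dx)$ gives
\[
 18\delta\ge\log\mu(g\,Q^kf)\ge\frac1p\Ent_\mu(Q^kw)-\frac{p-1}p\Ent_\mu(w).
\]
By homogeneity and approximation, for all bounded $w\ge0$,
\begin{equation}\label{contr}
 \Ent_\mu(Q^kw)\le\Big(1-\frac1{5L}\Big)\Ent_\mu(w)+36\delta\,\mu(w).
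\end{equation}

\emph{Step 4: conclusion.} One step of \eqref{ula} is a $(1+hL/2)$-Lipschitz map followed by a Gaussian convolution. These operations change a constant $\lambda$ in \eqref{lsi} into at most $(1+hL/2)^2\lambda+h$. Hence $\Lambda(Q^k(x,\cdot))\le se^{sL}\le15/L$ for every $x$. Inserting this bound and \eqref{contr} into
\[
 \Ent_\mu(g^2)=\int\Ent_{Q^k(x,\cdot)}(g^2)\,\mu(dx)+\Ent_\mu(Q^kg^2),
\]
we obtain
\[
 \Ent_\mu(g^2)\le150\,\mu(|Dg|^2)+180L\delta\,\mu(g^2)
\]
for bounded Lipschitz $g$. If $h\le h_0/d$ and $c$ is small enough, then $180L\delta\le1/2$, and Lemma \ref{lem-tight} gives $\Lambda(\mu)\le C$.

For general $h\le h_0$ it is enough to check that the number $\gamma$ in Lemma \ref{lem-tight} is positive. The measure $\mu=\mu Q$ has a continuous positive density. Choose a ball $O$ with $\mu(O^c)\le\frac14e^{-4(\beta+2)}$, where $\beta=180L\delta$. For every $f$ in the definition of $\gamma$, the sets $\{f=0\}\cap O$ and $\{f=1\}\cap O$ have Lebesgue measure bounded below, uniformly in $f$. The Poincar\'e inequality on $O$ then gives $\gamma>0$.
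\end{proof}

\end{document}
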